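\documentclass{amsart}
\usepackage{amssymb,amsmath}

\numberwithin{equation}{section}

\newcommand{\cM}{\mathcal{M}}
\newcommand{\cML}{\mathcal{ML}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\muTh}{\mu_{\mathrm{Th}}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\env}{\operatorname{env}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Id}{\operatorname{Id}}
\renewcommand{\Re}{\operatorname{Re}}
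\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem*{NNTheorem}{Theorem}
\theoremstyle{remark}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}

\title[Simple closed geodesics on individual surfaces of large genus]
{Masur--Veech volumes, convex bodies of quadratic differentials
and simple closed geodesics on individual surfaces of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We determine, up to a subexponential factor, the constant $B(X)$ in
Mirzakhani's count of simple closed geodesics on an individual closed
hyperbolic surface $X$ of large genus $g$. If the surfaces converge to
the hyperbolic plane in the sense of Benjamini--Schramm and their
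systoles are bounded below, then
$(6g-6)!\,B(X)=(3/\pi^2+o(1))^{2g}$. Without the bound on the systole
the formula acquires an explicit product over the short geodesics. As a
consequence we find the exponential order of the Weil--Petersson
variance of $B$ and the large deviations of $B$.

The proof identifies $B(X)$ with the volume of a convex body of
holomorphic quadratic differentials and shows that the exponential order
of this volume is governed by the local geometry of $X$. The constant
$3/\pi^2$ then comes from the count of square-tiled surfaces.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and statements of main theorems}

\subsection{The Mirzakhani function}

Let $X\in\cM_g$ be a closed hyperbolic surface of genus $g\ge2$.
Throughout the paper $d=6g-6$. Let $\muTh$ be the Thurston measure on
the space $\cML_g$ of measured laminations, normalized by counting
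integral multicurves. The \textit{Mirzakhani function} is
\[
B(X)=\muTh\{\lambda\in\cML_g:\ \ell_X(\lambda)\le1\}\,.
\]
Denote by $b_g$ its integral against the Weil--Petersson volume form, by
$V_g$ the Weil--Petersson volume of $\cM_g$, and by
$\overline B_g=b_g/V_g$ the mean value of $B$.

\begin{NNTheorem}[M.~Mirzakhani~\cite{Mi:growth}]
For every integral multicurve $\gamma$ there is a constant $c(\gamma)>0$
such that, for every $X\in\cM_g$, the number of geodesic multicurves on
$X$ of the topological type of $\gamma$ and of length at most $L$ is
asymptotic to $B(X)\cdot\frac{c(\gamma)}{b_g}\cdot L^d$ as
$L\to+\infty$.
\end{NNTheorem}

The topological factor $c(\gamma)/b_g$ can be computed through
intersection numbers. Much less is known about the geometric factor
$B(X)$. Call a primitive closed geodesic \textit{short} if its length is
at most $1/10$. Short geodesics are simple and pairwise disjoint. Let
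\[
\Theta(X)=\sum_{\gamma\text{ short}}
\log\frac{1}{\ell_\gamma\, w_\gamma}\ \ge0\,,
\qquad\text{where}\quad
\ell_\gamma=\ell_X(\gamma),\quad w_\gamma=\log\frac1{\ell_\gamma}\,.
\]
Mirzakhani~\cite{Mi:growth} proved that $B(X)e^{-\Theta(X)}$ is bounded
below on $\cM_g$. F.~Arana-Herrera and J.~Athreya~\cite{AA} proved that
it is bounded above, deduced that $B$ is square-integrable, and raised
the question of the behavior of $B$ and of its variance in large genus.
The constants in these bounds depend on $g$. To our knowledge, the
exponential order of $B(X)$ was not known for any explicit sequence of
surfaces of growing genus, nor for a random surface.

\subsection{Mean value and Masur--Veech volumes (after V.~Delecroix,
\'E.~Goujard, P.~Zograf and A.~Zorich)}

The paper~\cite{DGZZ} counts square-tiled surfaces according to the
stable graph of their cylinder decomposition. It shows that this flat
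count agrees, graph by graph, with the hyperbolic count of multicurves
integrated over $\cM_g$. This gives the exact constant in a relation
found by Mirzakhani in~\cite{Mi:earthquake}.

\begin{NNTheorem}[\cite{DGZZ}]
For $g\ge3$ the Masur--Veech volume of the moduli space of holomorphic
quadratic differentials equals
$\Vol\cQ_g=2\,(6g-6)\,(4g-4)!\;2^{4g-3}\,b_g$.
\end{NNTheorem}

\begin{NNTheorem}[A.~Aggarwal~\cite{Ag}]
One has $\Vol\cQ_g\sim\frac4\pi\left(\frac83\right)^{4g-4}$ as
$g\to+\infty$.
\end{NNTheorem}

\begin{NNTheorem}[M.~Mirzakhani, P.~Zograf~\cite{MZ}]
There is a constant $C>0$ such that, for every fixed $n\ge0$, the
Weil--Petersson volume of $\cM_{g,n}$ satisfies
$V_{g,n}\sim C g^{-1/2}(2g-3+n)!\,(4\pi^2)^{2g-3+n}$ as $g\to+\infty$.
\end{NNTheorem}

Since $\binom{6g}{2g}=(27/4)^{2g}e^{o(g)}$, the three theorems give
\begin{equation}
\label{eq:mean}
d!\;\overline B_g
=\left(\frac{27}{4}\cdot\frac{16}{9}\cdot\frac1{4\pi^2}\right)^{2g}e^{o(g)}
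=\left(\frac3{\pi^2}\right)^{2g}e^{o(g)}\,.
\end{equation}
Our aim is to make the flat count apply to a single hyperbolic surface.

\subsection{Formula for individual surfaces}

Let $\D$ be the Poincar\'e disc. A sequence of closed hyperbolic surfaces
$X_n$ \textit{converges to $\D$} (in the sense of Benjamini--Schramm,
see~\cite{ABB}) if for every $R>0$
\[
\frac{\Area\{x\in X_n:\ \inj(x)<R\}}{\Area(X_n)}\longrightarrow0\,.
\]
The genera of $X_n$ then tend to infinity. We usually omit the index $n$.

\begin{Theorem}
\label{th:main}
Along any sequence of closed hyperbolic surfaces converging to $\D$ one
has
\[
B(X)=\frac{1}{(6g-6)!}\cdot\left(\frac3{\pi^2}+o(1)\right)^{2g}\cdot
\prod_{\gamma\text{ short}}\frac1{\ell_\gamma\log(1/\ell_\gamma)}\,.
\]
\end{Theorem}

For arbitrary surfaces we get a version of the bounds
of~\cite{Mi:growth,AA} which is uniform in the genus.

\begin{Theorem}
\label{th:uniform}
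There is an absolute constant $C$ such that for all $g\ge2$ and all
$X\in\cM_g$
\[
C^{-g}\,e^{\Theta(X)}\le(6g-6)!\,B(X)\le C^{g}\,e^{\Theta(X)}\,.
\]
\end{Theorem}

Along a sequence converging to $\D$ there are $o(g)$ short geodesics (see
Section~\ref{ss:collars}). So $\Theta(X)=o(g)$ if the systoles are
bounded below. By~\cite{DGZZ} and~\cite{Ag}, the sum of $c(\gamma)/b_g$
over all types of simple closed curves is asymptotic to
$\sqrt{\pi/(24g)}$. Hence Theorem~\ref{th:main} has the following
consequence.

\begin{Corollary}
\label{cor:count}
Let $s_X(L)$ be the number of simple closed geodesics of length at most
$L$ on $X$. Along any sequence converging to $\D$ with systoles bounded
below,
\[
\lim_{L\to+\infty}\frac{s_X(L)}{L^{6g-6}}
=\frac{1}{(6g-6)!}\left(\frac3{\pi^2}+o(1)\right)^{2g}.
\]
\end{Corollary}

\begin{Example}
Corollary~\ref{cor:count} applies whenever the systole tends to infinity,
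for instance to the principal congruence covers of a closed arithmetic
surface. By~\cite{MP} it also applies, in probability, to uniformly
random covers of a fixed closed surface. No spectral gap is assumed.
\end{Example}

\subsection{Statistics of the Mirzakhani function}

Let $\Prob_g$, $\E_g$ and $\Var_g$ refer to the Weil--Petersson
probability measure on $\cM_g$.

\begin{Theorem}
\label{th:statistics}
As $g\to+\infty$,
\begin{equation}
\label{eq:variance}
\Var_g(B)=\overline B_g^{\,2}\,e^{o(g)}
=\frac1{((6g-6)!)^2}\left(\frac3{\pi^2}+o(1)\right)^{4g}.
\end{equation}
Moreover, for every $t>0$,
\begin{equation}
\label{eq:deviations}
\frac1g\log\Prob_g\big(B>e^{tg}\,\overline B_g\big)\to-2t\,,
\qquad
\frac1g\log\Prob_g\big(B<e^{-tg}\,\overline B_g\big)\to-\infty\,.
\end{equation}
\end{Theorem}

\begin{Remark}
Theorem~\ref{th:statistics} answers the question of~\cite{AA} for closed
surfaces on the exponential scale. We do not evaluate the factor
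$e^{o(g)}$ in~\eqref{eq:variance}, and we do not prove that
$B/\overline B_g$ has a limit distribution. Surfaces with cusps are not
treated.
\end{Remark}

\subsection{The unit ball as a convex body}
\label{ss:body}

Let $Q(X)$ be the space of holomorphic quadratic differentials on $X$.
The Petersson product makes it a Euclidean space of real dimension $d$.
We write $dq$ for its Lebesgue measure. For a continuous real function
$a$ on the circle let
\[
\env(a)=\inf_{v\in\C}\ \max_\theta\ \big(a(\theta)-\Re(ve^{i\theta})\big)\,.
\]
The functional $\env$ is sublinear and invariant under rotations. It lies
between the mean of $a$ and the maximum of $a$.

Given $x\in X$, choose a universal covering $\D\to X$ sending $0$ to $x$,
and write the lift of $q\in Q(X)$ as $\sum_{j\ge0}a_jz^j\,dz^2$. Define
\begin{equation}
\label{eq:A}
A_{q,x}(\theta)=\Re\sum_{j\ge0}
\frac{a_j\,e^{i(j+2)\theta}}{(j+1)(j+2)(j+3)}\,,
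\end{equation}
and let
\[
F(q,x)=\env(A_{q,x})\ge0\,,\qquad N(q)=\int_XF(q,x)\,dx\,,
\]
where $dx$ is the hyperbolic area. The function $N$ is sublinear, and in
particular convex.

\begin{Theorem}
\label{th:body}
There is a constant $c_g>0$ depending only on $g$ such that for all
$X\in\cM_g$
\[
d!\,B(X)=c_g\,I(X)\,,\qquad\text{where}\quad
I(X)=\int_{Q(X)}e^{-N(q)}\,dq=d!\,\Vol\{N\le1\}\,.
\]
\end{Theorem}

\begin{Remark}
The ingredients of Theorem~\ref{th:body} are largely known. The convex
body is the one introduced by W.~Thurston in~\cite{Th}. Our formula for
$N$ is an explicit form of the description by T.~Barbot and
F.~Fillastre~\cite{BF} of the length of a lamination as a volume in
co-Minkowski space, and its proof uses Codazzi tensors as in~\cite{BS}.
The comparison of measures is close to the symplectic results
of~\cite{SB} and~\cite{KS}. D.~Dumas~\cite{Du} proved its analog for the
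Hubbard--Masur map.

The new step is the use of convexity to show that the exponential order
of $I(X)$ is a local quantity. The model for such a statement is the
theorem of R.~Lyons~\cite{Ly} on the number of spanning trees of a graph.
\end{Remark}

\subsection{Structure of the paper}

Section~\ref{s:body} proves Theorem~\ref{th:body} and approximates $N$ by
functionals which involve finitely many derivatives of $q$. In
Section~\ref{s:local} we insert a Gaussian factor in the integral and
show that the result has the same exponential order for all surfaces
close to $\D$. Section~\ref{s:remove} removes the Gaussian factor. This
is where $\Theta$ appears. In Section~\ref{s:comparison} we integrate
over $\cM_g$, compare with~\eqref{eq:mean}, and prove
Theorems~\ref{th:main}, \ref{th:uniform} and~\ref{th:statistics}.
Appendix~\ref{a:graphs} bounds a sum over stable graphs used in
Section~\ref{s:comparison}.

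The letters $C,c$ denote positive constants which may change from line to
line. They are absolute unless a dependence is stated or shown by a
subscript.

\section{Proof of the volume formula for the Mirzakhani function}
\label{s:body}

\subsection{Quadratic differentials and measured laminations}

Note that $\Area(X)=2\pi d/3$. We use the same letter for an object on
$X$ and for its lift to $\D$. For nonnegative functions $\kappa$ on
$[0,\infty)$ and $f$ on $X$, unfolding gives
\begin{equation}
\label{eq:unfold}
\int_X\int_\D\kappa(\dist(x,y))\,f(y)\,dy\,dx
=\int_\D\kappa(\dist(0,y))\,dy\cdot\int_Xf\,.
\end{equation}

We view a measurable quadratic differential as a function on the unit
tangent bundle $T^1X$ satisfying
$q(e^{i\theta}\xi)=e^{2i\theta}q(\xi)$. Then $|q|$ and $q\overline{q'}$
are functions on $X$. This defines the norms $\|q\|_p$, the product
$\langle q,q'\rangle=\int_Xq\overline{q'}$ and the Hilbert space
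$L^2(X)$.

Let $P:L^2(X)\to Q(X)$ be the orthogonal projection. On lifts, $P$ is the
integral operator over $\D$ with the Bergman kernel for quadratic
differentials~\cite{Kra}. This kernel is invariant under isometries and
has modulus $\frac{3}{4\pi}\cosh^{-4}(\dist(x,y)/2)$.
By~\eqref{eq:unfold}, for all $R\ge0$,
\begin{equation}
\label{eq:tail}
\int_{\{x:\ \dist(x,\supp f)\ge R\}}|Pf|\le Ce^{-R}\,\|f\|_1\,.
\end{equation}

For $\lambda\in\cML_g$ let $\int_\lambda q$ be the integral of $q$,
evaluated on the unit tangents to the leaves, against the product of the
transverse measure and the arc length. Define $q_\lambda\in Q(X)$ by
\[
\langle q,q_\lambda\rangle=\int_\lambda q\qquad\text{for all }q\in Q(X)\,.
\]
The annular cover of $X$ associated with a simple closed geodesic
$\gamma$ is the cylinder $\{|\Im\zeta|<\pi/2\}/\ell_\gamma\Z$ with the
metric $|d\zeta|/\cos(\Im\zeta)$. By unfolding, $q_\gamma$ is the
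push-forward of $\frac2\pi d\zeta^2$ to $X$. In particular
\begin{equation}
\label{eq:q:gamma}
\|q_\gamma\|_1\le2\ell_\gamma\,.
\end{equation}
By Gardiner's formula~\cite{Ga}, $q_\lambda$ represents the differential
at $X$ of the length function of $\lambda$. We use two classical facts
about these differentials.

\begin{NNTheorem}[W.~Thurston~\cite{Th}, S.~Kerckhoff~\cite{Ke},
S.~Wolpert~\cite{Wo}]
The map $\Phi:\lambda\mapsto q_\lambda$ is a homeomorphism from $\cML_g$
onto $Q(X)$. There is an absolute constant $c_0\ne0$ such that
\begin{equation}
\label{eq:cosine}
\Im\langle q_\lambda,q_\mu\rangle=c_0\iint\cos\vartheta\;d\lambda\,d\mu\,,
\end{equation}
where the integral is taken over the crossings of $\lambda$ and $\mu$,
and $\vartheta\in(0,\pi)$ is the angle from $\lambda$ to $\mu$.
\end{NNTheorem}

\subsection{The image of the Thurston measure}

\begin{Proposition}
\label{pr:measure}
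One has $\Phi_*\muTh=c_g\,dq$, where $c_g>0$ depends only on $g$.
\end{Proposition}

\begin{proof}
The space $\cML_g$ is covered by the closed cones of weights on finitely
many complete train tracks~\cite{PH}. On each cone the Thurston
symplectic form $\omega$ has constant coefficients, and $\muTh$ is a
multiple of the volume of $\omega$ by a factor depending only on
$g$~\cite{MT}. Fix one of these cones. In this proof the constants may
depend on $X$ and on the track.

\smallskip
\noindent\textit{The map $\Phi$ is Lipschitz on the cone.}
We recall the argument of Thurston~\cite{Th} and F.~Bonahon~\cite{Bo}.
For a train path $p$ with $r$ branches, let $\lambda(p)$ be the
transverse measure of the leaves following $p$. In the first branch these
leaves fill an intersection of $r$ intervals, whose endpoints are linear
forms in the weights with coefficients $O(r)$. Hence
$|\lambda(p)-\mu(p)|\le Cr|\lambda-\mu|$. For a given $\lambda$ only
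$O(r)$ such paths have $\lambda(p)>0$, because the corresponding
intervals are separated by the first $r$ steps of the singular leaves.

Bi-infinite train paths lift to uniform quasi-geodesics in $\D$. Fix
$q\in Q(X)$. For such a path with a marked branch, integrate $q$ along
the corresponding geodesic, with respect to signed arc length, between
the projections of the two ends of the marked branch. Call the result
$h$. Then $\int_\lambda q$ is the integral of $h$ against the measure
which $\lambda$ induces on marked paths. For multicurves this is a
telescoping sum, and the general case follows by continuity.

The function $h$ varies by $O(e^{-cr})$ among paths which share their
central $2r+1$ branches. So $h=\sum_{r\ge0} h_r$, where $h_r$ depends
only on these branches and $|h_r|\le Ce^{-cr}$. Therefore
\[
\Big|\int_\lambda q-\int_\mu q\Big|
\le C\sum_{r\ge0}(r+1)^2e^{-cr}\,|\lambda-\mu|\,.
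\]

\noindent\textit{The map $\Phi$ is symplectic almost everywhere.}
Almost every $\lambda$ has maximal support. Fix such a $\lambda$ and let
$\mu\to\lambda$. Then $\supp\mu\to\supp\lambda$ in the Hausdorff
topology. Hence all angles in~\eqref{eq:cosine} tend uniformly to $0$ or
$\pi$, and $\mu$ is carried by a thin train track neighborhood of
$\lambda$.

At a crossing, orient the two leaves in nearly the same direction. The
sign of $\cos\vartheta$ is then the sign of the crossing. So
$\iint\operatorname{sign}(\cos\vartheta)\,d\lambda\,d\mu$ is half of the
algebraic intersection number of the lifts of $\lambda$ and $\mu$ to the
orientation cover of the neighborhood. Up to an absolute factor this is
$\omega(\lambda,\mu)$, see~\cite[\S3.2]{PH}. The geometric intersection
number is locally Lipschitz~\cite{Re} and $i(\lambda,\lambda)=0$, so
$i(\lambda,\mu)=O(|\mu-\lambda|)$. Thus, for a fixed nonzero multiple
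$\Omega$ of $\Im\langle\cdot,\cdot\rangle$,
\[
\Omega(q_\lambda,q_\mu-q_\lambda)
=\omega(\lambda,\mu-\lambda)+o(|\mu-\lambda|)\,.
\]
By Rademacher's theorem, $\Phi$ pulls back the $1$-form
$\Omega(q,\cdot)$ to the $1$-form $\omega(\lambda,\cdot)$ almost
everywhere. Pullback by a Lipschitz map commutes with the exterior
derivative in the sense of distributions. Hence $\Phi^*\Omega=\omega$
almost everywhere.

\smallskip
The volume of $\Im\langle\cdot,\cdot\rangle$ is $dq$. So the Jacobian of
$\Phi$ with respect to $\muTh$ and $dq$ is almost everywhere equal to a
constant depending only on $g$. Since $\Phi$ is bijective and Lipschitz
on each cone, the area formula completes the proof.
\end{proof}

\subsection{Estimates for the boundary function}

Let $\varphi_t$ be the geodesic flow and let $\xi_\theta$ be the unit
vector at $x$ with argument $\theta$. With $r=\tanh(t/2)$ we have
\begin{equation}
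\label{eq:circle}
q(\varphi_t\xi_\theta)
=\frac{(1-r^2)^2}{4}\sum_{j\ge0}a_jr^je^{i(j+2)\theta}\,.
\end{equation}
For integers $p\ge0$ let
\[
E_p(q,x)=\sum_{2^p\le j+1<2^{p+1}}\frac{|a_j|}{(j+1)(j+2)(j+3)}\,.
\]
Each $E_p$ is a seminorm in $q$, and $F\le\sum_pE_p$.

\begin{Lemma}
\label{lm:blocks}
One has $\|E_p(q,\cdot)\|_1\le C\|q\|_1$ and
$\|E_p(q,\cdot)\|_2\le C2^{-p/2}\|q\|_2$. The series~\eqref{eq:A}
converges uniformly, and
\begin{equation}
\label{eq:ray}
A_{q,x}(\theta)=\Re\int_0^\infty e^{-t}\,q(\varphi_t\xi_\theta)\,dt\,.
\end{equation}
\end{Lemma}

\begin{proof}
Take $r=1-2^{-p-1}$ in~\eqref{eq:circle}. Each of the $2^p$ terms of
$E_p$ is at most $C2^{-p}$ times the modulus of the corresponding Fourier
coefficient of $\theta\mapsto q(\varphi_t\xi_\theta)$. So $E_p(q,x)$ is
at most $C$ times the $L^1$-norm of this function of $\theta$. By
Cauchy--Schwarz and Parseval it is also at most $C2^{-p/2}$ times its
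$L^2$-norm. As $q$ is bounded, this gives uniform convergence. The two
inequalities follow by integration over $x$, since $\varphi_t$ preserves
the Liouville measure. Finally,~\eqref{eq:ray} follows
from~\eqref{eq:circle} and
\[
\int_0^\infty e^{-t}\,r^j\,\frac{(1-r^2)^2}4\,dt
=\frac12\int_0^1r^j(1-r)^2\,dr=\frac1{(j+1)(j+2)(j+3)}\,.\qedhere
\]
\end{proof}

\subsection{Proof of the volume formula}

\begin{Proposition}
\label{pr:length}
For all $\lambda\in\cML_g$ one has $N(q_\lambda)=\ell_X(\lambda)$.
\end{Proposition}

\begin{proof}
By continuity we may assume that $\lambda$ is a weighted multicurve. Let
$\delta_\lambda$ be the weighted arc length measure on $\lambda$, and let
$u$ solve $(2-\Delta)u=\delta_\lambda$ on $X$. Then
$\int_X2u=\ell_X(\lambda)$. We show that $F(q_\lambda,x)=2u(x)$ for all
$x\notin\lambda$.

The signed distance $\rho$ to a geodesic satisfies
$\nabla^2\sinh\rho=\sinh\rho\cdot\Id$. Near a component of $\lambda$ of
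weight $s$ put $v=u+s\max(\sinh\rho,0)$, and away from $\lambda$ put
$v=u$. In both cases $\Delta v=2v$, so $v$ is smooth. The tensors
$\nabla^2v-v\Id$ agree on overlaps and define a smooth symmetric tensor
$T$ on $X$. It is traceless. It is also divergence free, because
$\operatorname{div}\nabla^2v=d\Delta v-dv=dv$ in curvature $-1$. Hence
$T(\xi,\xi)=-\Re q'(\xi)$ for some $q'\in Q(X)$.

As distributions, $T=\nabla^2u-u\Id+(\nu\otimes\nu)\,\delta_\lambda$,
where $\nu$ is the unit normal to $\lambda$. Pair this identity with the
traceless divergence free tensor $\Re q$, where $q\in Q(X)$. The terms
with $u$ vanish, and we get
$-2\Re\langle q,q'\rangle=-\Re\int_\lambda q$. Thus $q'=q_\lambda/2$.

Along the geodesic ray issued from $x\notin\lambda$ in the direction
$\xi_\theta$ we now have
\[
u''-u=-\tfrac12\Re q_\lambda(\varphi_t\xi_\theta)-\sigma_\theta\,,
\]
where $\sigma_\theta$ is a nonnegative measure supported at the crossings
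with $\lambda$. The function $u$ is Lipschitz, so we may integrate
against $e^{-t}$ by parts. By~\eqref{eq:ray},
\[
A_{q_\lambda,x}(\theta)\le2u(x)+2\,du_x(\xi_\theta)\,,
\]
with equality when the ray does not cross $\lambda$. The inequality gives
$F(q_\lambda,x)\le2u(x)$.

The component of $\D\setminus\lambda$ containing $x$ lies in the convex
hull of its ideal boundary points. In the Klein model centered at $x$
this says that $0$ is a convex combination of directions for which
equality holds. Averaging over these directions kills every linear
function, which gives $F(q_\lambda,x)\ge2u(x)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:body}]
By Propositions~\ref{pr:measure} and~\ref{pr:length},
$B(X)=c_g\Vol\{N\le1\}$. The equality $I(X)=d!\Vol\{N\le1\}$ follows from
the homogeneity of $N$.
\end{proof}

\subsection{Truncation}

For an integer $m\ge4$ multiply the $j$-th term of~\eqref{eq:A} by
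$\max(1-\frac{j+2}m,0)$. This is the convolution of $A_{q,x}$ with a
Fej\'er kernel. Let $F_m(q,x)$ be the value of $\env$ on the result, and
let $N_m(q)=\int_XF_m(q,x)\,dx$. Both are sublinear in $q$.

\begin{Lemma}
\label{lm:truncation}
For all $X$, $q\in Q(X)$ and $m\ge4$ one has
$\frac16|q|\le F_m\le F$ pointwise, and
\[
\|F(q,\cdot)\|_2\le C\|q\|_2\,,\qquad
N(q)\le C\sqrt d\,\|q\|_2\,,\qquad
N(q)-N_m(q)\le C\sqrt{d/m}\;\|q\|_2\,.
\]
\end{Lemma}

\begin{proof}
Convolution with the Fej\'er kernel is positive, fixes constants and
preserves the space of functions $\Re(ve^{i\theta})$. Hence $F_m\le F$.
The probability density $(1+\cos(2\theta+\theta_0))/2\pi$ annihilates
these functions. Integrating against it with the best $\theta_0$ gives
$F_m\ge(1-\frac2m)\frac{|a_0|}{12}$, and $|a_0|=4|q|(x)$. The remaining
bounds follow from Lemma~\ref{lm:blocks}, since $F\le\sum_pE_p$ and
$F-F_m\le\sum_p\min(1,2^{p+1}/m)\,E_p$.
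\end{proof}

\section{Large genus asymptotics of the regularized integral}
\label{s:local}

\subsection{The regularized integral}

Fix $m\ge4$. For $f\in L^2(X)$ and $x\in X$, restrict the lift of $f$ to
the disc $D(x,1)\subset\D$ of radius $1$ and project it orthogonally onto
the holomorphic differentials on this disc. Let $J_xf\in\C^m$ be the
first $m$ Taylor coefficients of the projection. Monomials are orthogonal
on the disc, so each coefficient is an integral of $f$ against a bounded
function:
\begin{equation}
\label{eq:jet}
|J_xf|\le C_m\int_{D(x,1)}|f|\,.
\end{equation}
The vector $J_xf$ is defined up to rotations of the disc, which act
unitarily on $\C^m$. For $q\in Q(X)$ we have $F_m(q,x)=\psi_0(J_xq)$,
where $\psi_0$ is convex, Lipschitz and rotation invariant.

Convolve $\psi_0$ with a radial mollifier. This gives a convex rotation
invariant function $\psi$ with bounded first and second derivatives, and
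we arrange that $|\psi-\psi_0|\le1/m$. Let
\begin{equation}
\label{eq:H}
H_m(f)=\int_X\psi(J_xf)\,dx\,,\qquad\text{so that}\quad
|H_m-N_m|\le3d/m\ \text{ on }Q(X)\,.
\end{equation}

\begin{Proposition}
\label{pr:local}
Let $m\ge4$ and $\epsilon>0$. Along any sequence converging to $\D$ the
limit
\[
z(m,\epsilon)=\lim\frac1d\log\int_{Q(X)}e^{-H_m(q)-\epsilon\|q\|_2^2}\,dq
\]
exists, and it does not depend on the sequence. For the probability
measure proportional to the integrand one has
$\limsup\frac1d\,\E\|q\|_2^2\le C_0$, where the constant $C_0\ge1$ does
not depend on $m$ and $\epsilon$.
\end{Proposition}

We approximate this measure by a bounded number of steps of a noisy
gradient descent. The steps are given by the same formula on $\D$ for all
surfaces, so only the law of the noise depends on $X$.

\subsection{The noise seen from a random point}

Let $\varpi(y)=e^{-\frac32\dist(0,y)}$, which is integrable on $\D$. Let
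$\cH$ be the Hilbert space of measurable quadratic differentials on $\D$
with the norm $\|f\|_\cH^2=\int_\D|f|^2\varpi$. A vector $\xi\in T^1X$
determines a covering $\D\to X$, and we write $f^\xi$ for the
corresponding lift of $f\in L^2(X)$. Let $d\xi$ be the Liouville
probability measure. By~\eqref{eq:unfold},
\begin{equation}
\label{eq:lift}
\int\|f^\xi\|_\cH^2\,d\xi=\frac{\int_\D\varpi}{\Area(X)}\,\|f\|_2^2\,.
\end{equation}
We write $W_2$ for the quadratic Wasserstein distance between the laws of
two random vectors in a Hilbert space.

Let $G$ be the standard Gaussian vector of the real Euclidean space
$Q(X)$. Its lift is a circularly symmetric Gaussian field, whose
covariance is twice the sum of the translates of the Bergman kernel under
the deck group. Let $G^\infty$ be the circularly symmetric Gaussian field
on $\D$ whose covariance is twice the Bergman kernel.

\begin{Lemma}
\label{lm:noise}
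Along any sequence converging to $\D$ one has
$\int W_2(G^\xi,G^\infty)^2\,d\xi\to0$, where $W_2$ is taken in $\cH$.
\end{Lemma}

\begin{proof}
At every point $\E|G^\infty|^2=\frac3{2\pi}=d/\Area(X)$. Since
$\E\|G\|_2^2=d$, formula~\eqref{eq:lift} gives the exact equality
\begin{equation}
\label{eq:trace}
\int\E\|G^\xi\|_\cH^2\,d\xi=\E\|G^\infty\|_\cH^2\,.
\end{equation}
Fix $\delta>0$. Choose a disc $D\subset\D$ centered at $0$ whose
complement contributes less than $\delta$ to the right-hand side. Choose
$R_n\to\infty$ so slowly that the set $Y_n$ of vectors based at points
with $\inj\ge R_n$ has measure tending to $1$.

For $\xi\in Y_n$ the orbit of $0$ is $2R_n$-separated. So the nontrivial
deck transformations contribute $O_D(e^{-R_n})$ to the covariance of
$G^\xi$ on $D\times D$. The covariance operators of $1_DG^\xi$ thus
converge to that of $1_DG^\infty$ in Hilbert--Schmidt norm, and their
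traces converge too. As they are positive, they converge in trace norm.
For centered Gaussian vectors this implies
$W_2(1_DG^\xi,1_DG^\infty)\to0$, uniformly in $\xi\in Y_n$.

It follows that $Y_n\times D$ eventually accounts for all but $\delta$ of
the left-hand side of~\eqref{eq:trace}. Hence
$\limsup\int W_2(G^\xi,G^\infty)^2\,d\xi\le C\delta$.
\end{proof}

\subsection{Proof of the convergence}

We use the following estimate for the Langevin algorithm.

\begin{NNTheorem}[{A.~Dalalyan, A.~Karagulyan~\cite[Theorem~1]{DK}}]
Let $U$ be an $a$-strongly convex function on $\R^d$ with $b$-Lipschitz
gradient. Let $y$ be a random vector with density proportional to
$e^{-U}$, and let $0<\eta\le2/(a+b)$. Define
$y_{j+1}=y_j-\eta\nabla U(y_j)+\sqrt{2\eta}\,G_j$, where the $G_j$ are
independent standard Gaussian vectors. Then
\[
W_2(y_j,y)\le(1-a\eta)^j\,W_2(y_0,y)+2\,\frac ba\sqrt{\eta d}\,.
\]
\end{NNTheorem}

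\begin{proof}[Proof of Proposition~\ref{pr:local}]
The gradient of $H_m$ on $L^2(X)$ lifts to the operator
\[
\Psi(f)=\int_\D J_y^*\,\nabla\psi(J_yf)\,dy\,,
\]
which does not depend on $X$. It satisfies
\[
|\Psi(f)|\le C_m\,,\qquad
|\Psi(f)-\Psi(f')|(x)\le C_m\int_{D(x,2)}|f-f'|\,.
\]
So $\Psi$ is $C_m$-Lipschitz both on $L^2(X)$ and on $\cH$.

The operator $P$ is bounded on $\cH$. By Cauchy--Schwarz it suffices to
check that
\[
\int_\D e^{-2\dist(x,y)}\,\varpi(x)\,dx\le C\varpi(y)\,.
\]
Let $l=\dist(0,y)$. Suppose that $x$ is at distance $\rho$ from the
segment $[0,y]$ and projects to the point at distance $t$ from $0$. Then
the integrand is at most $Ce^{-2(l-t)-3t/2-7\rho/2}$, while the area
element grows like $e^\rho$. The integral is therefore $O(e^{-3l/2})$.

For $\beta\in[0,1]$ let $U=\beta H_m+\epsilon\|\cdot\|_2^2$ on $Q(X)$,
and let $q$ have density proportional to $e^{-U}$. The function $U$ is
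$2\epsilon$-strongly convex and its gradient is
$(2\epsilon+C_m)$-Lipschitz. Integration by parts gives
$\E\,\Re\langle q,\nabla U(q)\rangle=d$. By convexity and~\eqref{eq:H},
\[
\Re\langle q,\nabla H_m(q)\rangle\ge H_m(q)-H_m(0)\ge N_m(q)-2d\,.
\]
Therefore
\begin{equation}
\label{eq:virial}
\beta\,\E N_m(q)+2\epsilon\,\E\|q\|_2^2\le3d\,.
\end{equation}

Start the algorithm at $q_0=0$:
\[
q_{j+1}=(1-2\epsilon\eta)\,q_j-\eta\beta\,P\Psi(q_j)+\sqrt{2\eta}\,G_j\,.
\]
Let $\delta>0$. By the theorem above and~\eqref{eq:virial} there are
$\eta$ and $j$, independent of $X$, such that
$W_2(q_j,q)^2\le\delta d$. By~\eqref{eq:lift},
$\int W_2(q_j^\xi,q^\xi)^2\,d\xi\le C\delta$.

The lift $q_j^\xi$ is the image of $(G_0^\xi,\dots,G_{j-1}^\xi)$ under a
Lipschitz map $\cH^j\to\cH$ which depends neither on $X$ nor on $\xi$.
Let $q^{(\delta)}$ be the image of $j$ independent copies of $G^\infty$
under the same map. By Lemma~\ref{lm:noise},
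\[
\limsup\int W_2(q^\xi,q^{(\delta)})^2\,d\xi\le C\delta\,.
\]
So the laws of $q^{(\delta)}$ form a Cauchy family as $\delta\to0$. Their
limit is the law of a random element $q^\infty\in\cH$. It does not depend
on the sequence, and
\begin{equation}
\label{eq:limit}
\int W_2(q^\xi,q^\infty)^2\,d\xi\to0\,.
\end{equation}

The function $f\mapsto\psi(J_0f)$ is Lipschitz on $\cH$.
By~\eqref{eq:limit}, $\frac1d\E H_m(q)$ converges for each $\beta$, and
by~\eqref{eq:virial} it is bounded uniformly in $\beta$ and $X$. Now
\[
\log\int_{Q(X)}e^{-H_m-\epsilon\|q\|_2^2}\,dq
=\frac d2\log\frac\pi\epsilon-\int_0^1\E H_m(q)\,d\beta\,,
\]
so the first assertion follows by dominated convergence.

For the second assertion take $\beta=1$ and put
$\sigma(x)=(\E|q|^2(x))^{1/2}$. By~\eqref{eq:limit} there is a constant
$\sigma_\infty$ such that the mean of $(\sigma-\sigma_\infty)^2$ over $X$
tends to $0$. The law of $q$ is log-concave. By Borell's
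lemma~\cite{Bor}, the $L^2$-norm of any seminorm with respect to a
log-concave probability measure is at most an absolute constant times its
$L^1$-norm. Together with Lemma~\ref{lm:truncation}
and~\eqref{eq:virial} this gives
\[
\int_X\sigma\le C\,\E\|q\|_1\le C\,\E N_m(q)\le Cd\,.
\]
Hence $\sigma_\infty$ is bounded by an absolute constant. Finally,
$\E\|q\|_2^2/\Area(X)\to\sigma_\infty^2$.
\end{proof}

\section{Short geodesics and removal of the regularization}
\label{s:remove}

The goal of this section is the following statement.

\begin{Proposition}
\label{pr:I}
For every closed hyperbolic surface, $|\log I(X)-\Theta(X)|\le Cd$. There
is a number $z_*$ such that along any sequence converging to $\D$
\[
\log I(X)=z_*d+\Theta(X)+o(d)\,.
\]
\end{Proposition}

\subsection{Collars}
\label{ss:collars}

Let $k\le d/2$ be the number of short geodesics. For a short $\gamma$
define, in the coordinate $\zeta$ of its annular cover,
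\[
D_\gamma=\{|\Im\zeta|<\tfrac\pi2-2\ell_\gamma\}\ \subset\
D_\gamma^+=\{|\Im\zeta|<\tfrac\pi2-\ell_\gamma\}\,.
\]
By the collar theorem~\cite[Chapter~4]{Bu} the annuli $D_\gamma^+$ embed
disjointly in $X$, and the injectivity radius outside the union of the
$D_\gamma$ is bounded below by an absolute constant. The width of
$D_\gamma^+$ is at least $w_\gamma$. Each $D_\gamma$ has area between
$1/2$ and $1$ and is foliated by essential circles of length at most $1$.
In particular $k=o(d)$ along any sequence converging to $\D$.

A holomorphic quadratic differential on $D_\gamma^+$ has an expansion
\begin{equation}
\label{eq:modes}
q=\sum_{j\in\Z}\alpha_j\,e^{2\pi ij\zeta/\ell_\gamma}\,d\zeta^2\,,
\qquad \alpha_0=\frac1{\ell_\gamma}\int_\gamma q\,.
\end{equation}
Averaging over the circles $\Im\zeta=\mathrm{const}$ gives
\begin{equation}
\label{eq:periods}
\Big|\int_\gamma q\Big|\le\int_{D_\gamma^+}|q|\,,\qquad
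\Big|\int_\gamma q\Big|^2\le\ell_\gamma\int_{D_\gamma^+}|q|^2\,.
\end{equation}

\begin{Lemma}
\label{lm:gram}
Let $\gamma,\gamma'$ run over the short geodesics. For all
$s_\gamma\in\C$,
\[
\Big\|\sum_\gamma s_\gamma q_\gamma\Big\|_2^2
\le\sum_\gamma|s_\gamma|^2\ell_\gamma\,,
\qquad\text{and}\qquad
\det\big(\langle q_\gamma,q_{\gamma'}\rangle\big)
\ge\prod_\gamma\frac{\ell_\gamma}2\,.
\]
\end{Lemma}

\begin{proof}
The first inequality follows from the second bound in~\eqref{eq:periods}
by duality and Cauchy--Schwarz. For the determinant, write
$q_\gamma=\frac2\pi1_{D_\gamma^+}\,d\zeta^2+r_\gamma$. The remainder
$r_\gamma$ is the push-forward from the rest of the annular cover, so
$\|r_\gamma\|_1\le\frac4\pi\ell_\gamma^2$. It is holomorphic on each
$D_{\gamma'}^+$.

We have $\langle q_\gamma,q_{\gamma'}\rangle=\int_{\gamma'}q_\gamma$.
Divide the row $\gamma$ of the matrix by $\ell_\gamma$. By the first
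bound in~\eqref{eq:periods}, the resulting row differs from the
corresponding row of $\frac2\pi\Id$ by a vector of $\ell^1$-norm at most
$\frac4\pi\ell_\gamma\le\frac2{5\pi}$. By Gershgorin's theorem all
eigenvalues of the new matrix have modulus greater than $1/2$.
\end{proof}

\subsection{Lower bound}

\begin{Lemma}
\label{lm:lower}
For every $X$ and every $M\ge1$,
\[
I(X)\ge\exp\big(\Theta(X)-C_M\sqrt{kd}\,\big)
\int_{\{\|q\|_2^2\le Md\}}e^{-N(q)}\,dq\,.
\]
\end{Lemma}

\begin{proof}
We may assume $k\ge1$. Consider the $2k$-dimensional parallelepiped
\[
\cR=\Big\{\sum_{\gamma\text{ short}}(s_\gamma+it_\gamma)\,q_\gamma:\quad
0\le s_\gamma\le\frac1{\ell_\gamma}\,,\quad
0\le t_\gamma\le\frac1{\ell_\gamma w_\gamma}\Big\}\,.
\]
By Lemma~\ref{lm:gram} its volume is at least $2^{-k}e^{\Theta(X)}$.

We claim that $N\le C\sqrt{kd}$ on $\cR$. By Proposition~\ref{pr:length},
$N(\sum s_\gamma q_\gamma)\le k$. For $r=\sum it_\gamma q_\gamma$ use
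$N(r)\le\sum_p\|E_p(r,\cdot)\|_1$. For each $p$ split $r$ into two sums,
according to whether $\ell_\gamma\le2^{-p/2}$ or not.

A given $\gamma$ belongs to the first sum for $O(w_\gamma)$ values of
$p$. By Lemma~\ref{lm:blocks} and~\eqref{eq:q:gamma} it contributes
$O(1/w_\gamma)$ each time. The total is $O(k)$. By Lemma~\ref{lm:gram}
the second sum has squared $L^2$-norm at most $k2^{p/2}$, so by
Lemma~\ref{lm:blocks} it contributes at most $C2^{-p/4}\sqrt{kd}$.
Summation over $p$ proves the claim.

Let $E$ be the ball $\{\|q\|_2^2\le Md\}$. By subadditivity of $N$, for
every $r\in\cR$,
\[
\int_{E+r}e^{-N}\ge e^{-C\sqrt{kd}}\int_Ee^{-N}\,.
\]
Integrate this over $r\in\cR$. For a fixed $q$, the vectors $r$ with
$q\in E+r$ lie in a $2k$-dimensional ball of radius $\sqrt{Md}$. The
volume of this ball is $(\pi Md)^k/k!\le\exp(C_M\sqrt{kd})$. The lemma
follows.
\end{proof}

\subsection{Upper bound}

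Let $K=\{q\in Q(X):N(q)\le d\}$, so that $I(X)=d!\,d^{-d}\Vol K$. By
Lemma~\ref{lm:truncation}, $\|q\|_1\le6d$ on $K$.

Partition $X$ into at most $Cd$ measurable \textit{cells} as follows. The
annuli $D_\gamma$ are cells. Using a maximal separated set, divide their
complement into \textit{thick} cells $D$, each contained in a disc of a
fixed small radius, so that the concentric discs $D^+$ of twice this
radius are embedded and have bounded overlap. Define the \textit{mass} of
$q$ in a thick cell and in an annulus by
\[
t_D=\int_{D^+}|q|\,,\qquad
t_{D_\gamma}=\int_{D_\gamma^+}|q|+w_\gamma\Big|\Im\int_\gamma q\Big|\,.
\]
If $q=q_\lambda$, then $|\Im\int_\gamma q|\le C\,i(\lambda,\gamma)$
by~\eqref{eq:cosine}. The annuli are disjoint, so
$\sum_\gamma w_\gamma\,i(\lambda,\gamma)\le\ell_X(\lambda)=N(q)$. Hence
\begin{equation}
\label{eq:mass}
\sum_Dt_D\le Cd\qquad\text{for all }q\in K\,.
\end{equation}

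\begin{Lemma}
\label{lm:net}
Let $1\le s\le Cd$. Consider all differentials $1_Sq$, where $q\in K$ and
$S$ is a union of at most $s$ cells. They can be covered by
$\exp(\Theta(X)+C\sqrt{sd}\,)$ balls of radius $\sqrt s$ in $L^2(X)$.
\end{Lemma}

\begin{proof}
Fix a cell $D$ and $t\ge2$, and consider the restrictions to $D$ of the
differentials with $t_D\le t$.

If $D$ is thick, the $j$-th term of the Taylor series at the center of
$D^+$ has norm at most $Cte^{-cj}$ in $L^2(D)$. It suffices to specify
the first $C\log t$ terms, each with precision $c/\log t$. So the
restrictions are covered by $\exp(C\log^2t)$ unit balls.

Let $D=D_\gamma$. For $j\ne0$, the bound on $\int_{D^+}|q|$ shows that
$|\alpha_je^{2\pi ij\zeta/\ell_\gamma}|\le Ct|j|/\ell_\gamma^2$ on
$\partial D^+$. This function decays at the rate $2\pi|j|/\ell_\gamma$
into the annulus. Hence the $j$-th term of~\eqref{eq:modes} has norm at
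most $Cte^{-|j|}$ in $L^2(D)$, and these terms are treated as before. The
term $j=0$ ranges over a rectangle with sides at most
$Ct/\sqrt{\ell_\gamma}$ and $Ct/(w_\gamma\sqrt{\ell_\gamma})$. Since
$w_\gamma\sqrt{\ell_\gamma}<1$, the restrictions are covered by
$\exp(C\log^2t)/(\ell_\gamma w_\gamma)$ unit balls.

Now choose $S$, and for each cell of $S$ the integer
$n_D=\lfloor t_D\rfloor+2$. By~\eqref{eq:mass} these integers add up to
at most $Cd$. So there are at most $(Cd/s)^{2s}\le\exp(C\sqrt{sd})$
choices in all. For each choice take the product of the coverings above.
It remains to note that
$\sum\log^2n_D\le C\sum\sqrt{n_D}\le C\sqrt{sd}$.
\end{proof}

\begin{Lemma}
\label{lm:upper}
Let $z(m)=\sup_{\epsilon>0}z(m,\epsilon)$. Along any sequence converging
to $\D$,
\[
\limsup\frac{\log I(X)-\Theta(X)}d\le z(m)+\frac3m\,.
\]
\end{Lemma}

\begin{proof}
Fix $\delta\in(0,1/2)$. Put $R=\log(1/\delta)$ and $M_j=\delta^{-4j}$ for
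$1\le j\le\lceil1/\delta\rceil+1$. Far enough along the sequence,
$k\le d/M_j$ for all these $j$.

Let $q\in K$. By~\eqref{eq:mass} there is $j\le\lceil1/\delta\rceil$ such
that the thick cells with $M_j<t_D\le M_{j+1}$ have total mass at most
$C\delta d$. Let $S$ be the union of all the annuli and of the thick
cells with $t_D>M_j$. Define $S'\subset S$ in the same way using
$M_{j+1}$. Then $S$ has at most $C\delta^4d$ cells, $S'$ has at most
$Cd/M_{j+1}$ cells, and $\|1_{S\setminus S'}q\|_1\le C\delta d$. Put
\[
q'=P(1_{X\setminus S}\,q)=q-P(1_Sq)\,.
\]
Outside $S$ we have $|q|\le CM_j$ by the mean value inequality. So
$\|q'\|_2^2\le CM_jd$.

We estimate $N_m(q')$. Let $U$ be the $(R+1)$-neighborhood of $S'$. Its
area is at most $Cd/(\delta M_{j+1})$. By Cauchy--Schwarz and
Lemma~\ref{lm:truncation},
\[
\int_UF_m(q',x)\,dx\le C\sqrt{\Area(U)}\;\|q'\|_2\le C\delta d\,.
\]
Outside $U$ use $F_m(q',x)\le F(q,x)+F_m(-P(1_Sq),x)$. The first term
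integrates to at most $d$. By~\eqref{eq:jet}, \eqref{eq:unfold}
and~\eqref{eq:tail}, the second one integrates to at most
\[
C_m\int_{\{\dist(\cdot,S')\ge R\}}|P(1_Sq)|
\le C_m\big(\|1_{S\setminus S'}q\|_1+e^{-R}\|q\|_1\big)\le C_m\delta d\,.
\]
Thus $N_m(q')\le(1+C_m\delta)\,d$.

Apply Lemma~\ref{lm:net} with $s=C\delta^4d$, and let $f$ be the center
of a ball containing $1_Sq$. Then $q-Pf$ is within $\sqrt s$ of $q'$ in
$L^2(X)$. By Lemma~\ref{lm:truncation} it belongs to the set
\[
K'=\big\{N_m\le(1+C_m\delta)\,d\,,\quad\|\cdot\|_2^2\le Md\big\}
\subset Q(X)\,,
\]
where $M$ depends only on $\delta$. So $K$ is covered by
$\exp(\Theta(X)+C\delta d)$ translates of $K'$.

Take $\epsilon=\delta/M$. On $K'$ we have
$H_m+\epsilon\|\cdot\|_2^2\le(1+3/m+C_m\delta)\,d$. By
Proposition~\ref{pr:local},
\[
\tfrac1d\log\Vol K'\le z(m,\epsilon)+1+3/m+C_m\delta+o(1)\,.
\]
Since $d!\,d^{-d}=e^{-d+o(d)}$, the lemma follows on letting
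$\delta\to0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:I}]
A ball in $\R^d$ of radius comparable to $\sqrt d$ has volume $e^{O(d)}$.
So Lemma~\ref{lm:net} with $S=X$ gives $\log I(X)\le\Theta(X)+Cd$.
Lemma~\ref{lm:lower} with $M=1$ and the bound
$N(q)\le C\sqrt d\,\|q\|_2$ give $\log I(X)\ge\Theta(X)-Cd$.

Consider a sequence converging to $\D$. By Proposition~\ref{pr:local} and
Markov's inequality, the ball $\{\|q\|_2^2\le3C_0d\}$ eventually carries
at least half of the regularized integral. On this ball
$N\le H_m+Cd/\sqrt m$, by Lemma~\ref{lm:truncation} and~\eqref{eq:H}.
Here $C$ is absolute because $C_0$ is. Apply Lemma~\ref{lm:lower} with
$M=3C_0$, recall that $k=o(d)$, and take the supremum over $\epsilon$.
Together with Lemma~\ref{lm:upper} this gives
\[
z(m)-\frac C{\sqrt m}
\le\liminf\frac{\log I(X)-\Theta(X)}d
\le\limsup\frac{\log I(X)-\Theta(X)}d
\le z(m)+\frac3m\,.
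\]
The numbers $z(m)$ are finite by the first part of the proof, and they do
not depend on the sequence. It remains to let $m\to\infty$.
\end{proof}

\section{Comparison with the Masur--Veech volume}
\label{s:comparison}

The proof of Proposition~\ref{pr:I} gives no information on the value of
$z_*$. We obtain the product $c_g\,e^{z_*d}$ from~\eqref{eq:mean}. For
this we must show that surfaces which are far from $\D$ do not contribute
to the mean value.

\subsection{Surfaces with a large thin part}

For $R\ge1$ let $\cG_R\subset\cM_g$ be the set of surfaces on which the
points with $\inj<R$ occupy at most the fraction $1/R$ of the area.

\begin{Lemma}
\label{lm:bad}
As $g\to+\infty$ one has $\E_g\,e^{2\Theta}=e^{o(g)}$, and for every
fixed $R$
\[
\frac1g\log\E_g\big(e^{2\Theta}\,1_{\cM_g\setminus\cG_R}\big)\to-\infty\,.
\]
\end{Lemma}

\begin{proof}
On a surface $X$ choose a maximal family of disjoint simple closed
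geodesics of length at most $2R$ which contains all short geodesics. Let
$k_R(X)$ be its cardinality. We claim that
\begin{equation}
\label{eq:thin}
\Area\{\inj<R\}\le C_R\,k_R(X)\,.
\end{equation}
A point $x$ with $\inj(x)<R$ is the base of a simple geodesic loop of
length less than $2R$. This loop is homotopic to a simple closed geodesic
$\gamma$ with $\ell_\gamma<2R$ and
$\cosh\dist(x,\gamma)\le\sinh R/\sinh(\ell_\gamma/2)$. For a given
$\gamma$ such points occupy an area of at most $4\sinh R$. If $\gamma$ is
not in the family, then $\ell_\gamma>1/10$ and $\gamma$ crosses a member
of the family. In this case $x$ is within distance $C_R$ of that member.
This proves~\eqref{eq:thin}.

Fix $\tau\ge1$. Apply Lemma~\ref{lm:graphs} of the Appendix to the
function $f(b)$ equal to $\tau/(b\log b)^2$ on $(0,1/10]$, to $\tau$ on
$(1/10,2R]$, and to $0$ elsewhere. Our family contributes the term
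$\tau^{k_R(X)}e^{2\Theta(X)}$ to the sum in that lemma. The case $\tau=1$
gives the first assertion. Outside $\cG_R$ we have $k_R\ge c_R\,g$
by~\eqref{eq:thin}. So the second expectation is at most
$\tau^{-c_Rg}e^{o(g)}$, and $\tau$ is arbitrary.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorems~\ref{th:main} and~\ref{th:uniform}]
Fix $\delta>0$. There is $R$ such that, in every genus,
\begin{equation}
\label{eq:good}
|\log I(X)-z_*d-\Theta(X)|\le\delta g\qquad\text{for all }X\in\cG_R\,.
\end{equation}
Otherwise counterexamples for $R=1,2,\dots$ would form a sequence
converging to $\D$ and contradict Proposition~\ref{pr:I}.

Outside $\cG_R$ we have $I\le e^{\Theta+Cd}$. By Lemma~\ref{lm:bad} this
set is negligible for $\E_gI^2$, and $\Prob_g(\cG_R)\to1$. Since
$\Theta\ge0$, we get
\[
e^{z_*d-\delta g-o(g)}\le\E_gI\le(\E_gI^2)^{1/2}
\le e^{z_*d+\delta g+o(g)}\,.
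\]
As $\delta$ is arbitrary, Theorem~\ref{th:body} and~\eqref{eq:mean} give
\begin{equation}
\label{eq:constant}
c_g\,e^{z_*d}=d!\,\overline B_g\,e^{o(g)}
=\Big(\frac3{\pi^2}\Big)^{2g}e^{o(g)}\,,
\qquad
\E_gB^2=\overline B_g^{\,2}\,e^{o(g)}\,.
\end{equation}
Both theorems now follow from Theorem~\ref{th:body} and
Proposition~\ref{pr:I}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:statistics}]
The upper bounds for the variance and for the upper tail follow from the
second relation in~\eqref{eq:constant}. Fix a small $\delta>0$ and take
$R$ as in~\eqref{eq:good}. For large $g$,
\begin{equation}
\label{eq:ratio}
B(X)\ge\overline B_g\,e^{\Theta(X)-2\delta g}
\qquad\text{for all }X\in\cG_R\,.
\end{equation}
If $2\delta<t$, the event $B<e^{-tg}\,\overline B_g$ is disjoint from
$\cG_R$. So Lemma~\ref{lm:bad} gives the second limit
in~\eqref{eq:deviations}.

By Mirzakhani's integration formula~\cite{Mi:volumes}, the expected
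number of non-separating simple closed geodesics has density
$\frac12V_{g-1,2}(b,b)\,b/V_g$ with respect to their length $b$. This is
at least $cb$, because $V_{g-1,2}(b,b)\ge V_{g-1,2}\sim V_g$. A surface
has fewer than $3g$ short geodesics. Hence, for $0<a\le1/10$,
\[
\Prob_g(\sys\le a)\ge\frac{c\,a^2}g\,,\qquad
\E_g\big(e^{2\Theta}\,1_{\sys\le a}\big)
\ge\frac cg\int_0^a\frac{db}{b\log^2b}=\frac c{g\log(1/a)}\,.
\]
When $\log(1/a)=O(g)$, Lemma~\ref{lm:bad} shows that both bounds persist
after restriction to $\cG_R$.

Take $a=e^{-(t+3\delta)g}$. By~\eqref{eq:ratio}, for large $g$ the
surfaces in $\cG_R$ with $\sys\le a$ satisfy $B>e^{tg}\,\overline B_g$.
Letting $\delta\to0$ we get the first limit in~\eqref{eq:deviations}.

Take $a=e^{-g}$. The surfaces in $\cG_R$ with $\sys\le a$ satisfy
$B\ge2\overline B_g$, and thus $(B-\overline B_g)^2\ge B^2/4$.
By~\eqref{eq:ratio},
$\Var_g(B)\ge c\,g^{-2}e^{-4\delta g}\,\overline B_g^{\,2}$. This
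proves~\eqref{eq:variance}.
\end{proof}

\appendix

\section{Proof of the bound for the sum over stable graphs}
\label{a:graphs}

\begin{Lemma}
\label{lm:graphs}
Let $f\ge0$ be a measurable function on $(0,\infty)$ such that
$t=\int_0^\infty f(b)\,b\,e^b\,db$ is finite. Then
\[
\E_g\sum_{\{\gamma_1,\dots,\gamma_k\}}\ \prod_{i=1}^kf(\ell_{\gamma_i})
\le\exp\big(C_t\,g^{9/10}\big)\,,
\]
where the sum is taken over all sets of $k\ge0$ disjoint simple closed
geodesics.
\end{Lemma}

\begin{proof}
Group the terms by their stable graph $\Gamma$, as in~\cite{DGZZ}. A
vertex $v$ has genus $g_v$ and valency $n_v$. Put $\chi_v=2g_v-2+n_v$ and
$\chi=\sum_v\chi_v=2g-2$.

We use the inequalities $V_{h,n}(b_1,\dots,b_n)\le e^{\sum b_i/2}V_{h,n}$
and $V_{h,n+4}\le V_{h+1,n+2}$ from~\cite[\S3]{Mi:random}. The second
one, together with the theorem of Mirzakhani and Zograf for $n\le3$,
gives
\[
V_{g_v,n_v}\le C(4\pi^2)^{\chi_v}\chi_v!\,,\qquad
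V_g\ge c\,g^{-3/2}(4\pi^2)^\chi\,\chi!\,.
\]
By the integration formula~\cite{Mi:volumes}, a graph with $k\ge1$ edges
therefore contributes at most
\[
\frac{(Ct)^k\,g^{3/2}}{|\Aut\Gamma|}\cdot\frac{\prod_v\chi_v!}{\chi!}\,.
\]
Label the $s\le k+1$ vertices and the half-edges at each vertex, and
count all pairings of the half-edges. This gives
\begin{equation}
\label{eq:wick}
\sum_{\Gamma\text{ with }k\text{ edges}}\frac{\prod_v\chi_v!}{|\Aut\Gamma|}
\le\sum_{s,\,(n_v),\,(\chi_v)}\frac{(2k-1)!!}{s!}\prod_v\frac{\chi_v!}{n_v!}\,.
\end{equation}
The sum on the right has at most $4^k\binom{\chi+k}k$ terms.

Consider one term. Let $s_0$ be the number of vertices of genus $0$. They
have valency at least $3$, so $j=k-s_0\ge k/3$. For these vertices
$\chi_v!/n_v!\le1$. For the other vertices
$\chi_v!/n_v!=\binom{\chi_v}{n_v}(2g_v-2)!$, and their numbers $2g_v-2$
add up to $\chi-2j$. Hence
\[
\prod_v\frac{\chi_v!}{n_v!}\le\binom{\chi+2k}{2k}(\chi-2j)!\,,\qquad
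\frac{(2k-1)!!}{s!}\le\frac{2^kk!}{s_0!}\le4^kj!\,.
\]
We have $j!\,(\chi-2j)!\le\chi!/j!$ and $k\le3g$. So the right-hand side
of~\eqref{eq:wick} is at most $\chi!\,C^k(g/k)^{3k}k^{-k/3}$. The graphs
with $k$ edges thus contribute at most
\[
g^{3/2}\left(\frac{C_t\,g^{9/10}}{k}\right)^{10k/3}
\le g^{3/2}\exp\big(C_t\,g^{9/10}\big)\,.
\]
Summation over $k\le3g-3$ completes the proof.
\end{proof}

\end{document}
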